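# A minimum conductivity theorem in two dimensions, and dissipation at the quantum Hall transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider random Schrödinger operators with independent disorder that satisfy a Wegner estimate. In two dimensions we prove that, at every energy outside the region of complete localization, the dissipative Kubo–Greenwood conductivity, averaged over the logarithm of the energy resolution, is at least a universal multiple of $e^2/h$. In particular, every disordered Landau band contains an energy with this property. The proof gives a dimensionless criterion for localization in every dimension, without ergodicity. We also raise the Germinet–Klein lower bound on the transport exponent from $1/(2d)$ to $1/d$. At the quantum Hall transition this is the predicted diffusive value $1/2$.

## 1. Introduction

Mott [M] and Licciardello and Thouless [LT] proposed that a disordered two-dimensional conductor cannot have an arbitrarily small conductivity. In the scaling theory [T, AALR] this becomes the statement that a dimensionless conductance below a universal threshold forces localization. At a transition between two quantum Hall plateaus one accordingly expects diffusion, with a longitudinal conductivity of order $e^2/h$ [CD, HHB].

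The rigorous results have been much weaker.

* Localization implies zero conductivity [FS, AG].
* A jump of the Hall conductance forces a localization length to diverge [BES, AG].
* Germinet and Klein [GK2] proved that the local transport exponent is either $\beta(E)=0$, with complete localization, or $\beta(E)\ge 1/(2d)$.
* Germinet, Klein and Schenker [GKS] proved that each disordered Landau band contains an energy with $\beta(E)\ge1/4$. There the $p$-th moment of the position grows at least like $T^{p/4-6}$.
* Rojas-Molina [RM] extended the last two results to non-ergodic operators, including Delone–Anderson potentials. The rate $1/4$ is also the one obtained recently for disordered Chern insulators [PRR].

These bounds allow subdiffusive motion and zero conductivity. The conductivity at a topological transition has been computed for clean systems with conical band crossings (see [FMG]). For the random models above we know of no previous positive lower bound, even along a sequence of resolutions.

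We prove such a bound, with a constant that does not depend on the field, the disorder or the energy. The argument uses no symmetry, and it holds both on the lattice and in the continuum.

The preprint [O], on pure point spectrum for the non-magnetic planar Anderson model, contains a step in a similar spirit. It passes from the vanishing of a scattering energy of an auxiliary system to a fractional moment bound. We use neither its results nor its method.

## 2. Setting and results

### Operators

For $x\in\mathbb R^d$ let $\Lambda_r(x)=x+(-r,r]^d$, with indicator $\chi_{x,r}$. For $j\in\mathbb Z^d$ put $\mathbf 1_j=\chi_{j,1/2}$. Let $\omega=(\omega_j)_{j\in\mathbb Z^d}$ be independent random elements, not necessarily identically distributed. Fix $r_0\ge1$. The operator $H=H_\omega$ is measurable in $\omega$ and of one of two types.

* **Continuum.** $H=(-i\nabla-\mathbf A)^2+V_\omega$ on $L^2(\mathbb R^d)$. Here $\mathbf A$ is smooth and deterministic, and $V_\omega$ is real and uniformly bounded. The value $V_\omega(x)$ depends only on the $\omega_j$ with $|j-x|_\infty\le r_0$.
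* **Lattice.** $H$ is self-adjoint and uniformly bounded on $\ell^2(\mathbb Z^d;\mathbb C^N)$. The block $H(x,y)$ vanishes for $|x-y|_\infty>r_0$ and depends only on the $\omega_j$ with $|j-x|_\infty\le r_0$.

Delone–Anderson potentials are included, by grouping the impurities of each unit cell.

Write $G(z)=(H-z)^{-1}$, with kernel $G(x,y;z)$. On the lattice, integrals over space are sums and $|G(x,y;z)|$ is the Hilbert–Schmidt norm of the block.

### The Wegner estimate and the localized region

We are given self-adjoint finite-volume operators $H_\Lambda$ on *admissible* cubes $\Lambda$. These are the cubes whose side is a large multiple of a fixed length and whose centre lies in a fixed lattice (or anywhere). We require only that $H_\Lambda$ agree with $H$ on functions supported at least a fixed distance inside $\Lambda$.

The Wegner estimate at $E$, with exponent $s\in(0,1]$, is
$$\mathbb P\{\operatorname{dist}(E',\operatorname{spec}H_\Lambda)\le\delta\}\le Q\,\delta^s|\Lambda| \tag{W$_s$}$$
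for some $Q<\infty$, all $E'$ near $E$, all $\delta>0$ and all admissible $\Lambda$.

For a cube $\Lambda$ of side $\ell$, let $\chi^{\rm in}_\Lambda$ be the indicator of the concentric cube of side $\ell/3$. Let $\Gamma_\Lambda$ be the indicator of a boundary belt of fixed width. We write $E\in\Sigma_{\rm loc}$ if a Wegner estimate holds at $E$ and, for every $\theta>0$,
$$\limsup_{\ell\to\infty}\ \inf_{\Lambda\text{ of side }\ell}\ \mathbb P\big\{\|\Gamma_\Lambda(H_\Lambda-E)^{-1}\chi^{\rm in}_\Lambda\|\le\ell^{-\theta}\big\}=1, \tag{1}$$
where only admissible cubes are considered.

This is the starting hypothesis of the bootstrap multiscale analysis. For the models of [GK1, GK2, GKS, RM, PRR] it yields pure point spectrum and strong dynamical localization near $E$, and hence $\beta(E)=0$. See [GK2, Theorem 4.2] and [RM, Theorem 2.1]. We use this implication only in Corollary 4.

### A Thouless criterion

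Define
$$g(E,\eta)=\sup_{j\in\mathbb Z^d}\ \eta^2\,\mathbb E\int_{\Lambda_{1/2}(j)}\!dx\int dy\ |x-y|^d\,|G(x,y;E+i\eta)|^2 .$$
This quantity is dimensionless. Informally, it counts the levels within $\eta$ of $E$ in the volume explored in time $1/\eta$.

The *lower logarithmic density* of a set $\mathcal S\subset(0,1]$ is
$$\liminf_{\eta\to0}\frac1{\log(1/\eta)}\int_\eta^1 1_{\mathcal S}(t)\,\frac{dt}t .$$

**Theorem 1.** *Let $d\ge1$, $s\in(0,1]$ and $0<\vartheta<s/d$. There is $\varepsilon>0$, depending only on $d,s,\vartheta$, with the following property. If* (W$_s$) *holds at $E$ and $E\notin\Sigma_{\rm loc}$, then $\{\eta:g(E,\eta)>\varepsilon\}$ has lower logarithmic density at least $\vartheta$.*

### Conductivity

Let $d=2$. Call $H$ *covariant* if the $\omega_j$ are identically distributed and shifts of $\omega$ are implemented by (magnetic) translations. For a covariant operator $B$ put
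$$|||B|||^2=\mathbb E\|\mathbf 1_0B\|_{\rm HS}^2=\mathbb E\|B\mathbf 1_0\|_{\rm HS}^2 .$$
The two expressions agree by covariance. Hence multiplying $B$ on either side by a covariant contraction does not increase this norm.

With velocities $v_\alpha=i[H,X_\alpha]$, the current–current correlation measure $\mu$ on $\mathbb R^2$ is defined by
$$\iint|f_1(\lambda)|^2|f_2(\lambda')|^2\,d\mu=\sum_{\alpha=1}^2|||f_1(H)v_\alpha f_2(H)|||^2 ;$$
see [BGKS, CGH]. Let $w$ be a probability density and $w_\eta(\lambda)=\eta^{-1}w((\lambda-E)/\eta)$. The Kubo–Greenwood conductivity $\frac12(\sigma_{11}+\sigma_{22})$ at resolution $\eta$, in units of $e^2/h$, is
$$\sigma_w(E,\eta)=\pi^2\iint w_\eta(\lambda)\,w_\eta(\lambda')\,d\mu .$$

There are two standard choices of $w$.

* For the Lorentzian $w(t)=1/(\pi(1+t^2))$, the identity $[X_\alpha,G]=-iGv_\alpha G$ gives $\sigma_w=g$. This is the formula used in [FS, AG].
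* For the sharp window $w=\frac12 1_{[-1,1]}$ we get $\sigma_w=\frac{\pi^2}4S(\eta)$, where $S(\eta)=\eta^{-2}\mu([E-\eta,E+\eta]^2)$.

**Theorem 2 (minimum conductivity).** *For each $s\in(0,1]$ there is $\sigma_{\min}(s)>0$ with the following property. Let $d=2$, let $H$ be covariant and satisfy* (W$_s$) *at $E$, and let $E\notin\Sigma_{\rm loc}$. Then, for both choices of $w$,*
$$\liminf_{\eta\to0}\frac1{\log(1/\eta)}\int_\eta^1\sigma_w(E,t)\,\frac{dt}t\ \ge\ \sigma_{\min}(s). \tag{2}$$
*In particular $\limsup_{\eta\to0}\sigma_w(E,\eta)\ge\sigma_{\min}(s)$. If the dc limit $\eta\to0$ exists, it is at least $\sigma_{\min}(s)$.*

Thus vanishing conductivity at a single energy implies $E\in\Sigma_{\rm loc}$, a converse to [FS, AG].

The sharp window also controls other regularizations. Suppose $k\ge0$ and $k\ge k_0$ on $[-b,b]^2$. Then
$$\eta^{-2}\iint k\Big(\frac{\lambda-E}\eta,\frac{\lambda'-E}\eta\Big)d\mu\ \ge\ k_0b^2S(b\eta).$$
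This covers the relaxation-time Kubo formula with temperature and relaxation rate both equal to $\eta$.

### Transport

For $\mathcal X\in C_c^\infty(\mathbb R)$ with $\mathcal X\ge0$, let
$$\mathcal M(p,\mathcal X,T)=\sup_j\frac2T\int_0^\infty e^{-2t/T}\,\mathbb E\|\langle X-j\rangle^{p/2}e^{-itH}\mathcal X(H)\mathbf 1_j\|_{\rm HS}^2\,dt .$$
As in [GK2, RM], with $I$ ranging over open intervals,
$$\beta(E)=\sup_{p>0}\ \inf_{I\ni E}\ \sup_{\operatorname{supp}\mathcal X\subset I}\ \liminf_{T\to\infty}\frac{\log_+\mathcal M(p,\mathcal X,T)}{p\log T}.$$

**Theorem 3.** *Let* (W$_s$) *hold at $E\notin\Sigma_{\rm loc}$, and let $\mathcal X=1$ near $E$. Then for every $p>0$,*
$$\liminf_{T\to\infty}\frac{\log\mathcal M(p,\mathcal X,T)}{\log T}\ \ge\ \frac sd\,(p+2-d)-2 .$$
*In particular $\beta(E)\ge s/d$.*

### The quantum Hall transition

Consider three two-dimensional models.

**(a)** The random Landau Hamiltonian $H_B+\lambda\sum_{j\in\mathbb Z^2}\omega_ju(\cdot-j)$ of [GKS], with $B,\lambda>0$. Here $u\ge0$ is bounded, compactly supported, bounded below by a positive constant near $0$, and normalized by $\|\sum_ju(\cdot-j)\|_\infty=1$. The $\omega_j$ are i.i.d. with a bounded density supported in $[-M_1,M_2]\ni0$, and $\lambda(M_1+M_2)<2B$. The *bands* are $(2n-1)B+\lambda[-M_1,M_2]$ for $n\ge1$.

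**(b)** A finite-range Chern insulator with an i.i.d. potential of bounded, compactly supported density, as in [PRR, Theorem 1.5]. A *band* is a disorder-broadened band of nonzero Chern number whose two adjacent gaps remain open.

**(c)** The Delone–Anderson Landau Hamiltonian of [RM, Section 6], with disjoint Landau bands.

**Corollary 4.** *There is an absolute constant $\sigma_*>0$ such that, in each of these models, every band contains an energy $E_c$ with the following properties.*

1. *For each $\vartheta\in(0,1/2)$, we have $g(E_c,\eta)>\varepsilon(\vartheta)>0$ on a set of $\eta$ of lower logarithmic density at least $\vartheta$.*
2. *In models* (a) *and* (b)*, the conductivity at $E_c$ satisfies* (2) *with right-hand side $\sigma_*$.*
3. *If $\mathcal X=1$ near $E_c$, then $\mathcal M(p,\mathcal X,T)\ge T^{p/2-2-o(1)}$ for every $p>0$. In particular $\beta(E_c)\ge1/2$.*

*Proof.* Every band contains an energy $E_c$ with $\beta(E_c)>0$, by [GKS, Theorem 2.2], [PRR, Theorem 1.5] and [RM, Theorem 6.4] respectively. Hence $E_c\notin\Sigma_{\rm loc}$.

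The estimate (W$_s$) holds at all energies for every $s<1$. For (b) this is the classical Wegner estimate. For (a) and (c) see [GKS], [CHK] and [RM, Theorem 5.1].

Apply Theorem 1 with $s=\vartheta+1/2$, Theorem 2 with $s=1/2$, and Theorem 3 with $s\uparrow1$. ∎

**What is not proved.** We do not show that the dc limit exists, or that the conductivity bound holds at every small $\eta$. Our constants are effective but far below the numerical value, which is about $1/2$. Some hypothesis like (W$_s$) is needed in Theorem 2: at a clean Landau level the Hall conductance jumps, but $S(\eta)=0$ for small $\eta$.

### Outline

We introduce a length $R(\eta)$ over which solutions of $(H-E\mp i\eta)\psi=0$ are attenuated, and prove three statements.

* Dividing $\eta$ by a large constant $A$ multiplies $R$ by at most $A^{1+\delta}$.
* If $g(E,\eta)$ is below a universal threshold, it multiplies $R$ by at most $A^\delta$.
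* Outside $\Sigma_{\rm loc}$ we have $R(\eta)\ge\eta^{-s/d+o(1)}$.

Counting scales then gives Theorem 1.

The usual comparison of finite- and infinite-volume resolvents loses powers of the length and of $1/\eta$. We compare two absorption rates with a fixed ratio, which loses only that ratio (Proposition 6).

## 3. Local solutions

Fix $E$ and an integer $m\ge4$, to be chosen later, and put $L_0=12r_0$. Constants $C,c$ depend only on $d$ and $m$. Constants $K$ may also depend on the model, on $E$, and on other fixed parameters, but never on a scale or a position.

For nonreal $z$ put $U_z=|\operatorname{Im}z|\,G(z)$. Then $\|U_z\|\le1$ and $U_z^*=U_{\bar z}$. Inner products are antilinear in the first argument.

The domain of $H$ does not depend on $\omega$. Let $\mathcal D(x,r)$ be the set of $f$ in this domain that vanish outside $\Lambda_{r-r_0}(x)$. For such $f$, the vector $Hf$ vanishes outside $\Lambda_r(x)$ and depends only on the $\omega_j$ with $j\in\Lambda_r(x)$.

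Say that a vector $\psi$ *solves at $z$ in $\Lambda_r(x)$* if
$$\langle(H-\bar z)f,\psi\rangle=0\qquad\text{for all }f\in\mathcal D(x,r).$$
This property depends only on $\chi_{x,r}\psi$, and it passes to subcubes. For $L_0\le r\le r'$ define
$$\kappa_z(x;r,r')=\sup\big\{\|\chi_{x,r}\psi\|:\ \psi\text{ solves at }z\text{ in }\Lambda_{r'}(x),\ \|\chi_{x,r'}\psi\|\le1\big\},$$
and write $\kappa_z(x;L)=\kappa_z(x;L,2L)$. These quantities are measurable, because the solutions form the orthogonal complement of a countable family of measurable vectors.

**Lemma 5.**

1. *$\kappa_z(x;r,r')$ is at most $1$ and depends only on the $\omega_j$ with $j\in\Lambda_{r'}(x)$. For $r\le r'\le r''$,*
$$\kappa_z(x;r,r'')\le\kappa_z(x;r,r')\,\kappa_z(x;r',r'').$$
2. *$\|\chi_{x,L}U_z(1-\chi_{x,2L})\|\le\kappa_z(x;L)$.*
3. *If $\tilde\omega=\omega$ on $\Lambda_{2L}(x)$, then $\|\chi_{x,L}(U_z(\omega)-U_z(\tilde\omega))\|\le2\kappa_z(x;L)$.*
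4. *If $z\notin\mathbb R$ and $|z-E|\le2$, then $\kappa_z(x;L)\le KL^{-1}\|\chi_{x,L}G(z)(1-\chi_{x,5L/4})\|$.*

*Proof.* Part 1 follows from the definition.

For a unit vector $e$, both $U_z(1-\chi_{x,2L})e$ and $(U_z(\omega)-U_z(\tilde\omega))e$ solve at $z$ in $\Lambda_{2L}(x)$. Their norms are at most $1$ and $2$. This proves parts 2 and 3.

For part 4, take a smooth cutoff $\varphi$ at scale $L$ that equals $1$ on $\Lambda_{4L/3}(x)$ and is supported in $\Lambda_{5L/3}(x)$. If $\psi$ solves at $z$ in $\Lambda_{2L}(x)$, then
$$\varphi\psi=G(z)[H,\varphi]\psi .$$
It suffices to know that $[H,\varphi]\psi$ vanishes on $\Lambda_{5L/4}(x)$ and has norm at most $KL^{-1}\|\chi_{x,2L}\psi\|$.

On the lattice this is immediate. In the continuum, $\psi$ is locally $H^2$ by elliptic regularity, and
$$[H,\varphi]\psi=-2i\nabla\varphi\cdot(-i\nabla-\mathbf A)\psi-(\Delta\varphi)\psi .$$
The bound follows from Caccioppoli's inequality $\|\chi_{x,5L/3}(-i\nabla-\mathbf A)\psi\|\le K\|\chi_{x,2L}\psi\|$. ∎

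For $0<\eta\le1$ and $L\ge L_0$ set
$$a(\eta,L)=\max_\pm\ \sup_x\ \mathbb E\,\kappa_{E\pm i\eta}(x;L)^2 .$$
Define the **attenuation length**
$$R(\eta)=\min\{R\ge L_0:\ a(\eta,L)\le(R/L)^m\text{ for all }L\ge L_0\}.$$

It is finite, and in fact
$$R(\eta)\le K/\eta. \tag{3}$$
To see this, let $L\ge2^mL_0$ and partition $\Lambda_L(x)$ into $2^{md}$ cubes $\Lambda_{2^{-m}L}(y)$. Then $\kappa_z(x;L)^2\le\sum_y\kappa_z(y;2^{-m}L,L)^2$. By parts 1 and 4 of Lemma 5, each $\kappa_z(y;2^{-m}L,L)$ is at most $\min\{1,(K/(\eta L))^m\}$.

## 4. The renormalization inequality

Let $D_\alpha=[X_\alpha,U_{E+i\eta}]=-i\eta\,G(E+i\eta)\,v_\alpha\,G(E+i\eta)$. This is a bounded operator. Put
$$q(\eta,L)=L^{-2}\sup_x\sum_{\alpha=1}^d\mathbb E\|\chi_{x,7L}D_\alpha\chi_{x,7L}\|^2 .$$
Taking adjoints shows that $E-i\eta$ gives the same quantity.

**Proposition 6.** *There is $C_1\ge1$, depending only on $d$, such that for all $\eta\in(0,1]$, $A>1$ and $L\ge L_0$,*
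$$a(\eta/A,7L)\ \le\ C_1A^2\big[\,q(\eta,L)\,a(\eta/A,L)+a(\eta,L)\,\big]. \tag{4}$$

*Proof.* Let $z=E\pm i\eta$ and $z'=E\pm i\eta/A$, with the same sign, and write $U=U_z$. Fix a centre $x$ and abbreviate $\Lambda_r=\Lambda_r(x)$, $\chi_r=\chi_{x,r}$ and $\chi=\chi_{7L}$.

The *tiles* are the cubes $\Lambda_L(y)$ with $y\in x+2L\mathbb Z^d$. Each of $\Lambda_{3L}$, $\Lambda_{5L}$ and $\Lambda_{7L}$ is a union of tiles. The *double* of a tile is $\Lambda_{2L}(y)$. Put
$$\xi^2=\sum_{\Lambda_L(y)\subset\Lambda_{7L}}\big(\kappa_z(y;L)^2+\kappa_{\bar z}(y;L)^2\big),\qquad\text{so that}\quad\mathbb E\xi^2\le2\cdot7^d\,a(\eta,L).$$
Let $\varphi=\varphi_0((\cdot-x)/L)$, where $\varphi_0$ is a fixed smooth function with values in $[0,1]$, chosen so that $\varphi=1$ on $\Lambda_{4L}$ and $\varphi=0$ outside $\Lambda_{5L}$.

*Step 1: changing the absorption.* Let $\psi=\chi\psi$ solve at $z'$ in $\Lambda_{7L}$, with $\|\psi\|\le1$. Put $W=(z'-z)G(z)$. This is $U$ times a scalar of modulus less than $1$. Since $1-W=(H-z')G(z)$, the spectral theorem gives
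$$\|1-W\|\le1,\qquad\|(1-W)^{-1}\|\le A .$$

For $f\in\mathcal D(x,7L)$,
$$\langle(H-\bar z)f,\psi\rangle=(z'-z)\langle f,\psi\rangle=\langle(H-\bar z)f,W\psi\rangle .$$
Thus $h=(1-W)\psi$ solves at $z$ in $\Lambda_{7L}$, and $\|h\|\le1$. Summing over the tiles of $\Lambda_{5L}$ gives $\|\varphi h\|\le\xi$.

From the identity $(1-W)\varphi\psi=\varphi h-[W,\varphi]\psi$ we obtain
$$\|\chi_{2L}\psi\|\le\|\varphi\psi\|\le A\big(\xi+\|[U,\varphi]\chi\|\big). \tag{5}$$

*Step 2: resampling.* As in the fractional moment method [AENSS], we create independence by resampling. Let $\tilde\omega$ be obtained from $\omega$ by replacing the variables indexed in $\Lambda_{2L}$ with independent copies. Put
$$\tilde U=U_z(\tilde\omega),\qquad t=\|\chi[\tilde U,\varphi]\chi\| .$$
We split $[U,\varphi]$ into three pieces and estimate each by summing squares over tiles.

* The inner piece is $\chi_{3L}[U,\varphi]=-\chi_{3L}U(1-\varphi)$. The doubles of the tiles of $\Lambda_{3L}$ lie where $\varphi=1$. By Lemma 5(2), its norm is at most $\xi$.
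* The outer piece is $(1-\chi)[U,\varphi]=(1-\chi)U\varphi$, with adjoint $\varphi U_{\bar z}(1-\chi)$. The doubles of the tiles of $\Lambda_{5L}$ lie in $\Lambda_{7L}$. By Lemma 5(2), its norm is at most $\xi$.
* The doubles of the tiles of $\Lambda_{7L}\setminus\Lambda_{3L}$ do not meet $\Lambda_{2L}$. Lemma 5(3) gives $\|(\chi-\chi_{3L})(U-\tilde U)\|\le2\xi$. Hence $\|(\chi-\chi_{3L})[U,\varphi]\chi\|\le t+4\xi$.

Inserting these bounds in (5) gives $\kappa_{z'}(x;2L,7L)\le A(t+7\xi)$. By Lemma 5(1),
$$\kappa_{z'}(x;L,7L)\le A\,t\,\kappa_{z'}(x;L)+7A\xi. \tag{6}$$

*Step 3: averaging.* For $B=\chi\tilde U\chi$ and $k\in\mathbb R^d$, Duhamel's formula gives $\|[B,e^{ik\cdot X}]\|\le\|[k\cdot X,B]\|$. Writing $\varphi_0$ as a Fourier integral, we get
$$t\le C_dL^{-1}\sum_\alpha\|[X_\alpha,B]\| .$$
Since $\tilde\omega$ has the same law as $\omega$, it follows that $\mathbb Et^2\le C_d\,q(\eta,L)$.

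The variable $t$ is a function of $\tilde\omega$, while $\kappa_{z'}(x;L)$ depends only on the variables that were replaced. So the two are independent, and (6) yields
$$\mathbb E\,\kappa_{z'}(x;L,7L)^2\le C_dA^2\big[q(\eta,L)\,a(\eta/A,L)+a(\eta,L)\big]$$
for every $x$.

Finally, $\kappa_{z'}(x;7L)^2\le\sum_y\kappa_{z'}(y;L,7L)^2$, where the sum runs over the $7^d$ tiles of $\Lambda_{7L}$. This holds because each $\Lambda_{7L}(y)$ lies in $\Lambda_{14L}$. Taking expectations proves (4). ∎

**Lemma 7.** *Let $c_1=(2\cdot7^mC_1)^{-1}$ and $L_1\ge L_0$. If $q(\eta,L)\le c_1A^{-2}$ for all $L\ge L_1$, then*
$$R(\eta/A)\le C\max\{L_1,\ A^{2/m}R(\eta)\}.$$

*Proof.* Put $R'=7\max\{L_1,(2C_1A^2)^{1/m}R(\eta)\}$. The bound $a(\eta/A,L)\le(R'/L)^m$ is trivial for $L_0\le L\le R'$. If it holds at some $L\ge R'/7$, then (4) gives
$$a(\eta/A,7L)\le\frac1{2\cdot7^m}\Big(\frac{R'}L\Big)^m+C_1A^2\Big(\frac{R(\eta)}L\Big)^m\le\Big(\frac{R'}{7L}\Big)^m .$$
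By induction the bound holds for all $L\ge L_0$. Hence $R(\eta/A)\le R'$. ∎

## 5. Growth of the attenuation length

In the covariant two-dimensional case, with $U=U_{E+i\eta}$, put
$$F(\eta)=\sum_\alpha|||UD_\alpha U|||^2=\iint\frac{\eta^6\,d\mu}{((\lambda-E)^2+\eta^2)^2\,((\lambda'-E)^2+\eta^2)^2}. \tag{7}$$
This is finite. Indeed $v_\alpha G$ is bounded, and $|||G|||<\infty$ in two dimensions (in the continuum, by the diamagnetic inequality). We need $F$ only for the sharp window in Theorem 2.

**Lemma 8.** *Let $\nu=2m/(m+d)$.*

1. *For $L\ge L_0$, we have $q(\eta,L)\le C\,g(E,\eta)^{2/(d+2)}$.*
2. *For $L\ge R(\eta)$ and all $x$,*
$$\mathbb E\|\chi_{x,7L}D_\alpha\|^2+\mathbb E\|D_\alpha\chi_{x,7L}\|^2\le CL^2(R(\eta)/L)^\nu .$$
*In particular $q(\eta,L)\le C(R(\eta)/L)^\nu$.*
3. *In the covariant two-dimensional case, for $b\ge1$ and $L\ge R(\eta)$,*
$$q(\eta/b,L)\le C\big[(R(\eta)/L)^\nu+b^2F(\eta)\big].$$

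*Proof.* Write $z=E+i\eta$, $U=U_z$, $D=D_\alpha$ and $\chi=\chi_{x,7L}$. For $r>0$, tile space by the cubes $\Lambda_r(y)$ with $y\in2r\mathbb Z^d$, and split
$$U=U^{\rm near}+U^{\rm far},\qquad U^{\rm near}=\sum_y\chi_{y,r}U\chi_{y,3r}.$$
Split $D=D^{\rm near}+D^{\rm far}$ in the same way.

The operator $D^{\rm near}$ is a sum of $3^d$ operators, one for each relative position of two neighbouring tiles. Each is an orthogonal sum of blocks $\chi_{y,r}[X_\alpha-y_\alpha,U]\chi_{y',r}$ of norm at most $4r$. Hence
$$\|D^{\rm near}\|\le Cr. \tag{8}$$

*Part 1.* The kernel of $U^{\rm far}$ is that of $U$ restricted to a set of pairs at distance at least $2r$. So
$$\mathbb E\|\chi U^{\rm far}\|_{\rm HS}^2\le C(L/r)^dg(E,\eta).$$
Also $\|\chi D^{\rm far}\chi\|\le14L\|\chi U^{\rm far}\|$. Together with (8), this gives
$$q(\eta,L)\le C\big[(r/L)^2+(L/r)^dg(E,\eta)\big].$$
Optimizing over $r>0$ proves part 1.

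*Part 2.* Let $R=R(\eta)$ and $R\le r\le L$. Decompose the complement of $\Lambda_{3r}(y)$ into the shells $\Lambda_{3^{k+2}r}(y)\setminus\Lambda_{3^{k+1}r}(y)$ for $k\ge0$. Lemma 5(2) gives
$$\|\chi_{y,r}D(1-\chi_{y,3r})\|\le\sum_{k\ge0}2\cdot3^{k+2}r\,\kappa_z(y;3^kr).$$
Since $m\ge4$, the $L^2(\mathbb P)$ norm of the right-hand side is at most $Cr(R/r)^{m/2}$.

At most $C(L/r)^d$ tiles meet $\Lambda_{7L}(x)$. With (8) we get
$$\mathbb E\|\chi D\|^2\le Cr^2\big[1+(L/r)^d(R/r)^m\big].$$
Choose $r=(L^dR^m)^{1/(m+d)}$, so that the bracket equals $2$ and $r^2=L^2(R/L)^\nu$. The bound on $D\chi$ follows by using $\bar z$ and taking adjoints.

*Part 3.* Let $z'=E+i\eta/b$, $U'=U_{z'}$ and $D'=[X_\alpha,U']$. Put
$$M=(H-z)G(z')=1-i(b-1)U' .$$
Then $G(z')=MG(z)=G(z)M$, and therefore
$$D'=b^{-1}MDM=b^{-1}D-i(1-b^{-1})(U'D+DU')-b^{-1}(b-1)^2\,U'DU' .$$
Consequently
$$\|\chi D'\chi\|\le2\|D\chi\|+\|\chi D\|+b\,\|\chi U'DU'\|_{\rm HS}.$$

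Part 2 controls the first two terms. For the last, note that $U'=(b^{-1}M)U=U(b^{-1}M)$ and that $b^{-1}M$ is a covariant contraction. Hence
$$\mathbb E\|\chi U'DU'\|_{\rm HS}^2\le CL^2|||U'DU'|||^2\le CL^2|||UDU|||^2\le CL^2F(\eta).\qquad∎$$

**Proposition 9.** *For every $\delta>0$ one can choose $m$, $A>1$ and $\varepsilon>0$, depending only on $d$ and $\delta$, so that the following hold for all $\eta\in(0,1]$.*

1. *$R(\eta/A)\le A^{1+\delta}R(\eta)$.*
2. *If $g(E,\eta)\le\varepsilon$, then $R(\eta/A)\le A^\delta R(\eta)$.*
3. *In the covariant two-dimensional case, if $F(\eta)\le\varepsilon$, then $R(\eta/A)\le A^\delta R(\eta)$.*

*Proof.* Fix $m\ge4$ with $\max\{d,4\}/m<\delta$. For now $A>1$ is arbitrary.

*Part 1.* By Lemma 8(2), Lemma 7 applies with $L_1=CA^{2/\nu}R(\eta)$. Since $2/\nu=1+d/m$, this gives
$$R(\eta/A)\le CA^{1+d/m}R(\eta).$$

*Part 2.* Suppose $g(E,\eta)\le cA^{-d-2}$ with $c$ small. By Lemma 8(1), Lemma 7 applies with $L_1=L_0$. This gives
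$$R(\eta/A)\le CA^{2/m}R(\eta).$$

*Part 3.* Suppose $F(\eta)\le cA^{-2}$ with $c$ small. We take $m$ shorter steps. Put $A_0=A^{1/m}$ and $\eta_k=\eta A_0^{-k}$. By Lemma 8(3), for $0\le k<m$,
$$q(\eta_k,L)\le c_1A_0^{-2}\qquad\text{for all }L\ge L_1:=CA_0^{1+2/m}R(\eta).$$
Lemma 7 with ratio $A_0$ gives $R(\eta_{k+1})\le C\max\{L_1,A_0^{2/m}R(\eta_k)\}$. After $m$ steps,
$$R(\eta/A)\le CA_0^2L_1\le CA^{4/m}R(\eta).$$

Now take $A$ so large that the three constants $C$ are absorbed into the powers of $A$. Then take $\varepsilon=cA^{-d-2}$. ∎

## 6. Removing the absorption

This is the only place where the Wegner estimate is used.

**Lemma 10.** *Assume* (W$_s$) *at $E$. Suppose there are $\gamma\in(0,s/d)$, $\tau>0$ and a sequence $\eta\to0$ along which, with $L=\eta^{-\gamma}$,*
$$\sup_x\ \inf_{|z-E|\le2\eta}\ \mathbb E\,\kappa_z(x;L)^2\le\eta^\tau .$$
*Then $E\in\Sigma_{\rm loc}$.*

*Proof.* Throughout, $\eta$ is a sufficiently small member of the sequence. Choose $\rho>0$ with $s(1-\rho)>\gamma d$, and put $\Delta=\eta^{1-\rho}$.

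*Step 1: passing to the real energy.* Consider the event that
$$\|(H-E)f\|\ge\Delta\|f\|\qquad\text{for all }f\in\mathcal D(x,2L). \tag{9}$$
Take an admissible cube $\Lambda$ with side in $[5L,6L]$ and centre within a bounded distance of $x$. If (9) fails, then $H_\Lambda$ has spectrum within $\Delta$ of $E$. So (9) fails with probability at most $K\Delta^sL^d$.

Assume (9) and $|z-E|\le2\eta$. Let $\psi=\chi_{x,2L}\psi$ solve at $E$ in $\Lambda_{2L}(x)$, with $\|\psi\|\le1$. For $f\in\mathcal D(x,2L)$,
$$|\langle(H-\bar z)f,\psi\rangle|=|z-E|\,|\langle f,\psi\rangle|\le\frac{2\eta}{\Delta-2\eta}\,\|(H-\bar z)f\|\le4\eta^\rho\,\|(H-\bar z)f\| .$$
Hence the projection of $\psi$ onto the closure of $(H-\bar z)\mathcal D(x,2L)$ has norm at most $4\eta^\rho$. The orthogonal component of $\psi$ solves at $z$ and has norm at most $1$. So on the event (9),
$$\kappa_E(x;L)\le\kappa_z(x;L)+4\eta^\rho .$$

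Taking expectations and then the infimum over $z$, we obtain
$$\sup_x\mathbb E\,\kappa_E(x;L)^2\le2\eta^\tau+32\eta^{2\rho}+K\eta^{s(1-\rho)-\gamma d}\le L^{-3\tau'}$$
for some fixed $\tau'>0$. By Chebyshev's inequality, $\mathbb P\{\kappa_E(x;L)>L^{-\tau'}\}\le L^{-\tau'}$ for every $x$.

*Step 2: improving the power.* Fix an integer $k\ge1$ and put $L'=(2k+1)L$. Use the tiles $\Lambda_L(y)$ with $y\in x+2L\mathbb Z^d$. With probability at least $1-(4k+1)^dL^{-\tau'}$, all tiles with $|y-x|_\infty\le4kL$ have $\kappa_E(y;L)\le L^{-\tau'}$.

On this event, let $\psi$ solve at $E$ in $\Lambda_{2L'}(x)$. Its norm on any such tile is at most $3^{d/2}L^{-\tau'}$ times its largest norm on that tile and its neighbours. Iterating $k$ times from the tiles of $\Lambda_{L'}(x)$ gives
$$\kappa_E(x;L')\le K_kL^{-k\tau'}.$$

*Step 3: the finite-volume resolvent.* Let $\Lambda$ be an admissible cube with centre $x$ and side $\ell\in[5L',6L']$. By (W$_s$), we have $\|(H_\Lambda-E)^{-1}\|\le\ell^{1+d/s}$ except on an event of probability $O(\ell^{-s})$.

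Every vector $(H_\Lambda-E)^{-1}\Gamma_\Lambda e$ solves at $E$ in $\Lambda_{2L'}(x)$, and the inner cube of $\Lambda$ lies in $\Lambda_{L'}(x)$. So, with probability tending to $1$ uniformly in $x$,
$$\|\chi^{\rm in}_\Lambda(H_\Lambda-E)^{-1}\Gamma_\Lambda\|\le K_kL^{-k\tau'}\ell^{1+d/s}.$$
Given $\theta$, choose $k$ with $k\tau'>\theta+1+d/s$ and take adjoints. This proves (1). ∎

As a consequence, if (W$_s$) holds at $E\notin\Sigma_{\rm loc}$ and $0<\gamma'<s/d$, then
$$R(\eta)\ge\eta^{-\gamma'}\qquad\text{for all sufficiently small }\eta. \tag{10}$$
Otherwise, pick $\gamma\in(\gamma',s/d)$. Along a sequence $\eta\to0$ we would have $a(\eta,\eta^{-\gamma})\le\eta^{m(\gamma-\gamma')}$, and Lemma 10 would give $E\in\Sigma_{\rm loc}$.

## 7. Proofs of the theorems

### Proof of Theorem 1

Put $\delta=(s/d-\vartheta)/2$ and take $m,A,\varepsilon$ from Proposition 9. They depend only on $d,s,\vartheta$.

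For $t\in(1/A,1]$, let $N_n(t)$ be the number of $k\in\{0,\dots,n-1\}$ with $g(E,tA^{-k})>\varepsilon$. By (10), Proposition 9 and (3), for large $n$ and all such $t$,
$$A^{n(s/d-\delta)}\le R(tA^{-n})\le A^{\delta n+N_n(t)}R(t)\le KA^{\delta n+N_n(t)}.$$
Thus $N_n(t)\ge\vartheta n-K$. Integrating against $dt/t$ over $(1/A,1]$ gives
$$\int_{A^{-n}}^1 1_{\{g(E,\eta)>\varepsilon\}}\,\frac{d\eta}\eta\ \ge\ \vartheta\log(A^n)-K .$$
The model enters only through $K$, which disappears after dividing by $\log(A^n)$ and letting $n\to\infty$. ∎

### Proof of Theorem 2

Take $\vartheta=s/4$, let $\varepsilon$ be as in the preceding proof, and put $\sigma_{\min}(s)=\varepsilon\vartheta$. For the Lorentzian we have $\sigma_w=g$, so (2) follows from Theorem 1.

For the sharp window, repeat the counting argument with Proposition 9(3) in place of Proposition 9(2). It gives
$$\liminf_{\eta\to0}\frac1{\log(1/\eta)}\int_\eta^1F(t)\,\frac{dt}t\ \ge\ \varepsilon\vartheta. \tag{11}$$

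It remains to compare $F$ with $S$. Let $k_t$ be the integrand in (7) at resolution $t\le1$, and put $\rho=\max\{|\lambda-E|,|\lambda'-E|\}$. Then
$$k_t\le\frac{t^2}{(\rho^2+t^2)^2}\quad\text{everywhere},\qquad k_t\le4t^2k_1\quad\text{where }\rho>1 .$$
Integrating in $t$ gives
$$\int_\eta^1F(t)\,\frac{dt}t\le\frac12\iint_{\rho\le1}\frac{d\mu}{\max\{\rho,\eta\}^2}+2F(1).$$

On the other hand, $S(t)=t^{-2}\mu\{\rho\le t\}$, so
$$\int_\eta^1S(t)\,\frac{dt}t=\frac12\iint_{\rho\le1}\Big(\frac1{\max\{\rho,\eta\}^2}-1\Big)d\mu .$$
Since $\mu\{\rho\le1\}\le16F(1)$, we conclude that
$$\int_\eta^1S(t)\,\frac{dt}t\ge\int_\eta^1F(t)\,\frac{dt}t-10F(1).$$
As $F(1)<\infty$ and $\sigma_w=\frac{\pi^2}4S\ge S$, (11) implies (2). ∎

### Proof of Theorem 3

Suppose the claim fails. Then $\mathcal M(p,\mathcal X,T)\le T^\zeta$ along a sequence $T\to\infty$, for some $\zeta$ with $\zeta+2<\frac sd(p+2-d)$. Choose $\gamma\in(0,s/d)$ with $\zeta+2<\gamma(p+2-d)$. Put $\eta=1/T$ and $L=T^\gamma$.

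As in [GK2], Plancherel's theorem gives, for every $j$,
$$\int_{\mathbb R}\mathbb E\|\langle X-j\rangle^{p/2}G(E'+i\eta)\mathcal X(H)\mathbf 1_j\|_{\rm HS}^2\,dE'\le\pi T\,\mathcal M(p,\mathcal X,T). \tag{12}$$

Let $|E'-E|\le\eta$. Since $\mathcal X=1$ near $E$, we have $\|G(E'+i\eta)(1-\mathcal X(H))\|\le K$ for large $T$. Apply Lemma 5(4) at $z=E'-i\eta$ and take adjoints. This gives
$$\kappa_{E'-i\eta}(x;L)^2\le KL^{-2}+KL^{-2-p}\sum_j\|\langle X-j\rangle^{p/2}G(E'+i\eta)\mathcal X(H)\mathbf 1_j\|_{\rm HS}^2 ,$$
where $j$ runs over the $O(L^d)$ unit cells that meet $\Lambda_L(x)$.

Take expectations, average over $E'\in[E-\eta,E+\eta]$, and use (12). For every $x$,
$$\inf_{|z-E|\le2\eta}\mathbb E\,\kappa_z(x;L)^2\le KL^{-2}+KT^{2+\zeta}L^{d-2-p}.$$
By the choice of $\gamma$, the right-hand side is at most $\eta^\tau$ for some $\tau>0$ and all large $T$ in the sequence. Lemma 10 then gives $E\in\Sigma_{\rm loc}$, a contradiction.

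Dividing the resulting bound by $p$ and letting $p\to\infty$ gives $\beta(E)\ge s/d$. ∎
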